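\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathrm H}
\newcommand{\bb}{\mathrm b}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Polynomial Bounds in the Volume]{Collapsing with Curvature Bounded Below : Polynomial Bounds on Eigenvalues and Diffeomorphism Types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that under a lower bound on sectional curvature and an upper bound on diameter, the positive eigenvalues of the $p$-form Laplacian are bounded below by a power of the volume. The exponent cannot be chosen to depend only on the dimension. As an application, the simply connected manifolds of dimension $n \ge 5$ which obey such bounds, and have volume at least $v$, fall into a number of diffeomorphism types that is polynomial in $1/v$.
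\end{abstract}
\maketitle

\section{Introduction} \label{sect1}

Colbois and Courtois found that a positive eigenvalue of the $p$-form Laplacian can tend to zero while the curvature and diameter stay bounded, and that the volume must then tend to zero \cite{CC1}. Lott constructed a limit operator for such a collapse, and used it to describe the mechanisms which produce small eigenvalues \cite{L1,L2}. A limit operator does not tell how small these eigenvalues are. Its construction also depends on the structure theory of \cite{CFG}, which requires an upper curvature bound. In this paper we estimate the size of the small eigenvalues, in all degrees, with the curvature only bounded below.

Let $\lambda_{p,1}(M) \le \lambda_{p,2}(M) \le \ldots$ be the eigenvalues of the $p$-form Laplacian. The first $\bb_p(M)$ of them vanish.

\begin{definition}
For $n \ge 2$, $K \ge 0$ and $0 < v \le \frac12$, let $\mathcal M(n,K,v)$ be the class of connected closed Riemannian $n$-manifolds with $\sec \ge -K$, $\diam \le 1$ and $\vol \ge v$.
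\end{definition}

Our first result is that a small eigenvalue decays at most polynomially in the volume.

\begin{theorem} \label{th1}
There is a constant $C(n)$ such that the following holds with $N = C(n) \, e^{n \sqrt K}$, for all $M \in \mathcal M(n,K,v)$.\\
1. For all $p$ and all $j > \bb_p(M)$,
\[
\lambda_{p,j}(M) \: \ge \: v^{N} j^{2/n}.
\]
2. For $1 \le q \le \infty$, each smooth exact form $\omega$ is the weak differential of a continuous form $\eta$ with $\|\eta\|_{L^q} \le v^{-N} \|\omega\|_{L^q}$.
\end{theorem}

The rate of decay is one of the two problems around which Jammes' survey \cite{J2} is organized. With two-sided curvature bounds, polynomial estimates are known for $1$-forms on principal torus bundles over a fixed base, and for $p$-forms on certain circle bundles \cite{CC2,J1}. A general polynomial estimate was stated in \cite{CT}, but Mantuano observed that its proof uses a false lemma \cite{Ma}. Her replacement decays exponentially in the size of a good cover, and that size is a power of $1/v$. To our knowledge, Theorem \ref{th1} is new even when the curvature is bounded on both sides.

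For fixed $v$, Theorem \ref{th1} gives the uniform lower bounds suggested in \cite[Section 3]{L3}; see \cite{BMT,HM} for noncollapsing results under other hypotheses. Our concern here is the dependence on $v$.

Jammes asked whether the first positive eigenvalue is bounded below by a multiple of $\vol(M)^2$, with either two-sided or lower curvature bounds \cite{J2}. The answer is negative, and no other exponent that depends only on $n$ will do.

\begin{theorem} \label{th2}
Let $n \ge 5$ and $m \ge 2$. There are connected closed Riemannian $n$-manifolds $\{M_T\}_{T=1}^\infty$ with $|\sec| \le C(n) (\log m)^2$, $\diam(M_T) \le 1$ and $\vol(M_T) \rightarrow 0$, such that the $2$-form Laplacian of $M_T$ has a positive eigenvalue which is at most $C(n,m) \vol(M_T)^{2m}$.
\end{theorem}

Thus for $n \ge 5$ and large $K$, the logarithm of the best exponent in Theorem \ref{th1} is comparable to $\sqrt K$. Theorem \ref{th2} also disproves the lower bound by $\mathrm{inj}(M)^{4n^2+4n-2}$ that was deduced from \cite{CT} in \cite{CC2}.

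We now turn to topology. Gromov bounded the Betti numbers in terms of $n$ and $K$ \cite{Gr}. The order of the torsion has no such bound, but it is polynomial in $1/v$.

\begin{theorem} \label{th3}
With $N$ as in Theorem \ref{th1}, each $M \in \mathcal M(n,K,v)$ satisfies $|\Tors \HH_*(M;\Z)| \le v^{-N}$.
\end{theorem}

Extending Cheeger's finiteness theorem \cite{Ch}, Grove, Petersen and Wu showed that $\mathcal M(n,K,v)$ contains finitely many homotopy types and, if $n \ge 5$, finitely many diffeomorphism types \cite{GP,GPW}. Counting nerves of coverings, as in \cite{GP}, bounds the number of homotopy types by the exponential of a power of $1/v$. Our main application is a polynomial finiteness theorem.

\begin{theorem} \label{th4}
For $n \ge 5$ and $K \ge 0$, there is a number $N' = N'(n,K)$ such that for all $v \in (0,\frac12]$, the simply connected manifolds in $\mathcal M(n,K,v)$ represent at most $v^{-N'}$ diffeomorphism types.
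\end{theorem}

Polynomial growth does occur in Theorems \ref{th3} and \ref{th4}, already for $n=7$ and $K=0$; see Example 1. We do not know whether Theorem \ref{th4} holds without simple connectivity.

The upper estimates all come from a chain-level form of Gromov's theorem, Proposition \ref{tame}. It says that a fine discretization of $M$ can be deformed to a complex of bounded rank, by an integral chain homotopy of polynomially bounded norm. Cramer's rule then loses a power of $1/v$, rather than an exponential. The closest earlier result is Weiss' theorem that $M$ is dominated by a complex with a bounded number of cells \cite{We}, which does not involve norms. Theorem \ref{th1} enters into Theorem \ref{th4} through index theory. It bounds the Pontryagin classes, for which Chern--Weil theory gives no direct estimate in our setting.

Section \ref{sect2} constructs two gradient flows. Section \ref{sect3} contains Proposition \ref{tame} and the proof of Theorem \ref{th3}. Theorems \ref{th1} and \ref{th2} are proved in Section \ref{sect4}, and Theorem \ref{th4} in Section \ref{sect5}.

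We write $|xy|$ for distance, $B(x,r)$ for an open ball and $U^r$ for the open $r$-neighborhood of $U$. The letters $c$ and $C$ denote positive constants which depend only on $n$ and may change from line to line. We rescale $M \in \mathcal M(n,K,v)$ to have diameter $D = \max(4,\sqrt K)$. By the Bishop--Gromov inequality, we then have
\begin{equation} \label{norm}
\sec \ge -1, \qquad \diam(M) = D \ge 4, \qquad \vol B(x,1) \ge \nu \ \text{ for all } x,
\end{equation}
where $\nu = c \, e^{-(n-1)D} v \le \frac12$, and $M$ is covered by $J \le C e^{(n-1)D}$ unit balls. We assume (\ref{norm}) from now on. The rescaling increases lengths, so it suffices to prove Theorems \ref{th1} and \ref{th3} for the rescaled metric with $\nu^{CJ}$ in place of $v^N$. Constant factors will often be absorbed into powers of $\nu$.

\section{Gradient Flows} \label{sect2}

In this section we construct two deformations of balls. The first halves the radius, is available at all but boundedly many scales, and does not involve the volume. The second contracts a small ball to a point, with constants that are polynomial in $1/\nu$.

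A function $f$ is $\kappa$-concave if $(f \circ \gamma)'' \le \kappa$, as distributions, along unit speed geodesics $\gamma$. The distance from $z$ is $\coth(\rho)$-concave outside of $B(z,\rho)$, and an infimum of $\kappa$-concave functions is $\kappa$-concave. By the Riemannian convolution of Greene and Wu \cite{GW}, an $A$-Lipschitz $\kappa$-concave function on an open set is, on each compact subset, a uniform limit of smooth functions $\tilde f$ with $|\nabla \tilde f| \le A + o(1)$ and $\Hess \tilde f \le \kappa + o(1)$. If $\Hess \tilde f \le \kappa$ then the flow of $\nabla \tilde f$ for time $t$ has a differential of norm at most $e^{\kappa t}$.

\begin{definition}
Given $o \in M$ and $0 < s \le 1$, put $f_s = \dist(\cdot, M - B(o,2s))$. We call $s$ regular for $o$ if
\begin{equation} \label{reg}
f_s(y) \: \le \: 2s - |oy| + s/400 \qquad \text{whenever } |oy| \le s.
\end{equation}
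\end{definition}

The set $M - B(o,2s)$ is nonempty since $D \ge 4$. We always have $f_s(y) \ge 2s - |oy|$, with equality at $o$.

\begin{lemma} \label{compress}
1. For each $o$, at most $C$ of the numbers $1, \frac12, \frac14, \ldots$ fail to be regular for $o$.\\
2. Suppose that $4r$ is regular for some $o \in B(x,2r)$. Then there is a homotopy $F_t : B(x,r) \rightarrow B(x,5r)$, $0 \le t \le 8r$, from the inclusion to a map into $B(o,r/2)$. Each $F_t$ is $e^6$-Lipschitz and $|\partial_t F_t| \le 2$.
\end{lemma}
\begin{proof}
1. For each nonregular $s$, choose a point $y_s$ violating (\ref{reg}) and a minimal geodesic from $o$ to $y_s$. As $f_s(y_s) \le 2s + |oy_s|$, we have $|oy_s| > s/800$. Suppose that $s' \ge 1600 s$ is also nonregular. The geodesic to $y_{s'}$ contains points $y'$ and $z$ with $|oy'| = |oy_s|$ and $|oz| = 2s$. Then
\[
|y_s y'| \: \ge \: f_s(y_s) - |y'z| \: > \: s/400.
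\]
If $\theta$ is the angle between the two geodesics then Toponogov's theorem gives $|y_s y'| \le \theta \sinh s \le 2 s \theta$. Hence $\theta \ge 1/800$. A set of unit vectors with this separation has at most $C$ elements, and the claim follows.

2. Put $s = 4r$. The function $f_s$ is $\coth(s/2)$-concave on $B(o,3s/2)$. Choose a smooth $\tilde f$ near $\overline{B}(o,s)$ with $|\tilde f - f_s| \le s/800$, $|\nabla \tilde f| \le 2$ and $\Hess \tilde f \le 3/s$. Let $\gamma$ be a minimal geodesic from $y$ to $o$, where $s/10 \le |oy| \le s$. Then
\[
\frac{s}{10} - \frac{s}{200} \: \le \: \tilde f(\gamma(s/10)) - \tilde f(y) \: \le \: \frac{s}{10} \langle \nabla \tilde f, \gamma'(0) \rangle + \frac{3s}{200}.
\]
Thus in this region the flow of $\nabla \tilde f$ decreases the distance to $o$ at a rate of at least $4/5$. It maps each of $B(o,4r)$ and $B(o,3r)$ into itself, and at time $2s$ it has carried them into $B(o,s/8)$. Up to that time its differential has norm at most $e^6$. Finally, $B(x,r) \subset B(o,3r) \subset B(x,5r)$, and a minimal geodesic between points of $B(x,r)$ lies in $B(x,2r) \subset B(o,4r)$.
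\end{proof}

The next lemma is a quantitative form of the local contractibility of \cite{GP}. Lipschitz contractions by gradient flows appear in \cite{FMY,MY}, and the concave function below is of Perelman's type \cite{Pe}. To get polynomial constants, we let the center of the ball move with the flow.

\begin{lemma} \label{contract}
There is a number $L_0 = C \nu^{-2}$ such that if $r \le 1/L_0$ then the inclusion $B(o,r) \rightarrow B(o,L_0 r)$ has a piecewise smooth nullhomotopy $F_t$, with $|dF_t| \le 2$ and with tracks of length at most $L_0 r$.
\end{lemma}
\begin{proof}
Put $h = 2r$. Let $Z$ be a unit ball whose center is at distance $2$ from $o$. Let $\xi$ be a unit vector at $x \in B(o,h)$. By Bishop's inequality, the points reached from $x$ by minimal geodesics of length at most $4$, whose initial vector $u$ satisfies $|\langle u,\xi \rangle| \le \theta$, fill a volume of at most $C \theta$. Taking $\theta = c \nu$, we see that the average of $\langle u,\xi\rangle^2$ over $Z$ is at least $\mu = c \nu^2$.

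On $B(o,h)$, put
\[
f(x) \: = \: \frac{1}{\vol Z} \int_Z \phi(|xz| - |oz|) \, dz, \qquad \phi(t) = t - \frac{t^2}{2h}.
\]
Here $0 \le \phi' \le 2$. Along a unit speed geodesic $\gamma$, the function $\ell(t) = |\gamma(t) z| - |oz|$ satisfies $\ell'' \le 3$, so $(\phi \circ \ell)'' \le 6 - (\ell')^2/h$. Hence $f$ is $2$-Lipschitz and $(6 - \mu/h)$-concave. We may assume that $h \le \mu/24$. Smoothing then gives a function $\tilde f$ on $\overline{B}(o,3h/4)$ with $|\nabla \tilde f| \le 3$ and $\Hess \tilde f \le -\mu/(2h)$.

Apply the flow of $\nabla \tilde f$ to $B(o,r)$ for time $h/12$. Points travel at most $r/2$ and the differential has norm at most $1$ throughout. At the end it has norm at most $e^{-\mu/24}$, so the image lies in the ball of radius $e^{-\mu/24} r$ around the image of $o$. Repeat the construction with this ball. The total length of a track is at most $C r/\mu$. After finitely many steps the ball is so small that the radial contraction is smooth, with differential of norm at most $2$, and we finish with it.
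\end{proof}

\section{Chain Maps of Bounded Rank} \label{sect3}

In this section we prove the chain-level form of Gromov's theorem and deduce Theorem \ref{th3}. The induction on compressible balls is that of \cite{Gr}. We replace its spectral sequence by an explicit homotopy, and keep track of scales and norms.

For $U \subset M$, let $X(U;\epsilon)$ be the simplicial set whose $k$-simplices are the tuples $(x_0,\ldots,x_k)$ of points of $U$ with diameter at most $\epsilon$. Let $C_*(U;\epsilon)$ be its unnormalized integral chain complex, with the $\ell^1$-norm. The norm and the rank of a homomorphism between complexes will always refer to its restriction to degrees at most $n+1$.

\begin{definition}
Let $U \subset V \subset M$ and $a \ge 1$. The pair $(U,V)$ is $(m,a)$-tame at scale $r$ if for each $t \in (0,\frac12]$, the inclusion $\iota : C_*(U;t^a r) \rightarrow C_*(V;tr)$ can be written over $\Z$ as
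\begin{equation} \label{tameeq}
\iota = g + \partial h + h \partial, \qquad \rank(g) \le m, \qquad \|h\| \le t^{-a}.
\end{equation}
\end{definition}

Then $g$ is a chain map and $\|g\| \le C t^{-a}$. Tameness persists if we shrink $U$, or enlarge $V$, $m$ or $a$. A change of $r$ by a bounded factor can be compensated by increasing $a$.

\begin{lemma} \label{cover}
Let $\rho \le 8^{-n-3}$ and let $Y$ be a maximal $\frac{\rho}{2}$-separated subset of $U$. Suppose that for $y \in Y$ and $0 \le \ell \le n+1$, the pair $(B(y,8^\ell \rho), B(y,5 \cdot 8^\ell \rho))$ is $(m,a)$-tame at scale $8^\ell \rho$. Then $(U, U^{8^{n+2} \rho})$ is $(Cm|Y|,a')$-tame at scale $\rho$, where $a'$ depends only on $n$ and $a$.
\end{lemma}
\begin{proof}
After increasing $a$, the given pairs are all tame at scale $\rho$. Put $t_{n+2} = t$ and $t_\ell = t_{\ell+1}^a$. For a tuple $I = (y_0,\ldots,y_k)$ in $Y$, write $|I| = k$ and $B_I^\ell = \bigcap_i B(y_i,8^\ell \rho)$. For $0 \le \ell \le n+2$, consider the subcomplex
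\[
E^\ell \: = \: \bigoplus_I \, I \otimes C_*(B_I^\ell; t_\ell \rho) \: \subset \: C_*(Y;\infty) \otimes C_*(M;\infty).
\]
For $x \in U$, choose $y(x) \in Y$ with $|x \, y(x)| < \rho/2$. The Alexander--Whitney formula
\[
(x_0,\ldots,x_k) \: \mapsto \: \sum_{j=0}^k (y(x_0),\ldots,y(x_j)) \otimes (x_j,\ldots,x_k)
\]
defines a chain map $C_*(U;t_0 \rho) \rightarrow E^0$. Augmentation of the first factor defines a chain map $E^{n+2} \rightarrow C_*(U^{8^{n+2}\rho};t\rho)$. Both have norm at most $C$, and their composite through $E^0 \subset E^{n+2}$ is the inclusion. It is therefore enough to deform the inclusion $E^0 \rightarrow E^{n+2}$.

If $B_I^\ell \ne \emptyset$ then $B_I^\ell \subset B(y_0,8^\ell \rho)$ and $B(y_0,5 \cdot 8^\ell \rho) \subset B_I^{\ell+1}$. So the inclusion $C_*(B_I^\ell;t_\ell \rho) \rightarrow C_*(B_I^{\ell+1};t_{\ell+1} \rho)$ equals $g_I + \partial h_I + h_I \partial$, as in (\ref{tameeq}). Define $H_\ell : E^\ell \rightarrow E^{\ell+1}$ by $H_\ell(I \otimes \sigma) = (-1)^{|I|} I \otimes h_I \sigma$. Then
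\[
G_\ell \: := \: \iota - \partial H_\ell - H_\ell \partial \: = \: R_\ell + N_\ell,
\]
where $R_\ell(I \otimes \sigma) = I \otimes g_I \sigma$ and $N_\ell$ lowers $|I|$ by one. By the Bishop--Gromov inequality, at most $C|Y|$ tuples with $|I| \le n+1$ have $B_I^\ell \ne \emptyset$. Hence $\rank(R_\ell) \le Cm|Y|$.

In degrees at most $n+1$ we have $N_{n+1} \cdots N_0 = 0$, and so
\[
G_{n+1} \cdots G_0 \: = \: \sum_\ell G_{n+1} \cdots G_{\ell+1} \, R_\ell \, N_{\ell-1} \cdots N_0.
\]
This has rank at most $Cm|Y|$. It is homotopic to the inclusion by $\sum_\ell \iota H_\ell G_{\ell-1} \cdots G_0$, whose norm is at most $t_0^{-C}$.
\end{proof}

The following proposition makes no use of the volume bound.

\begin{proposition} \label{tame}
There is a number $a = a(n)$ with the following property. If $r \le 1$ and $U \subset M$ is covered by $J'$ balls of radius $r$, then $(U,U^{r/2})$ is $(CJ',a)$-tame at scale $r$.
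\end{proposition}
\begin{proof}
By Lemma \ref{cover}, it suffices to show that $(B(x,r),B(x,5r))$ is tame at scale $r$ for each dyadic $r \le \frac14$, with constants depending only on $n$. Define the depth of $(x,r)$ to be the minimum, over $o \in B(x,5r)$, of the number of dyadic $s \in (4r,1]$ which are not regular for $o$. By Lemma \ref{compress}.1, the depth is at most $C$. We use descending induction. Assume that the claim holds, with uniform constants, for depth greater than $k$. Let $(x,r)$ have depth $k$, and fix $t \in (0,\frac12]$.

Put $x_0 = x$ and $r_j = 2^{-j} r$. As long as $2r_j > tr$ and $4 r_j$ is regular for some point of $B(x_j,2r_j)$, let $x_{j+1}$ be such a point. The balls $B(x_j,5r_j)$ are nested, so each $(x_j,r_j)$ has depth at least $k$. The process stops at an index $j$ with $2^j \le 4/t$. We claim that there are $m'$ and $a' \ge 2$, depending only on $n$ and $k$, such that
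\begin{equation} \label{last}
C_*(B(x_j,r_j);t^{a'} r_j) \longrightarrow C_*(B(x,5r);tr)
\end{equation}
is homotopic to a map of rank at most $m'$, by a homotopy of norm at most $t^{-a'}$.

If $2 r_j \le tr$ then coning with the vertex $x_j$ gives a homotopy of norm one to a map of rank one. Otherwise, $4r_j$ is nonregular for every point of $B(x_j,2r_j)$. Then $(y,r')$ has depth greater than $k$ for all $y \in B(x_j,r_j)$ and all dyadic $r' \le r_j/8$. The claim follows from the induction hypothesis and Lemma \ref{cover}, with $\rho = 8^{-n-3} r_j$.

Now concatenate the $j$ homotopies from Lemma \ref{compress}.2. This moves $B(x,r)$ into $B(x_j,r_j)$, within $B(x,5r)$, through $e^{6j}$-Lipschitz maps. We can select at most $C/t$ of these maps, including the first and the last, so that consecutive ones are $\frac{tr}{2}$-close. Put $\epsilon = e^{-6j} t^{a'} r_j$, so that $\epsilon \ge t^{a'+30} r$. The sum of the prism operators between consecutive maps is a homotopy $C_*(B(x,r);\epsilon) \rightarrow C_{*+1}(B(x,5r);tr)$ of norm at most $C/t$. It joins the inclusion to the composite of a chain map of norm one with (\ref{last}). This completes the induction.
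\end{proof}

We collect the linear algebra that will be needed. Part 2 of the next lemma is a familiar estimate of Gabber; see \cite{So}.

\begin{lemma} \label{linalg}
In a free abelian group $F$ with a given basis, let $S$ be a set of vectors of $\ell^1$-norm at most $P$, with $P \ge 2$. Suppose that $S$ generates a subgroup $\Lambda$ of rank at most $m$.\\
1. Each $z \in \Lambda \otimes \R$ is a real combination of at most $m$ elements of $S$, with coefficients bounded by $P^{m} \|z\|$.\\
2. $|\Tors(F/\Lambda)| \le P^m$.\\
3. $\Lambda$ has a basis whose elements have norm at most $mP$.\\
4. The kernel of an integer matrix with $m$ columns, and entries bounded by $P$, is spanned over $\Q$ by integer vectors with entries bounded by $(mP)^m$. At most $(2P+1)^{m^2}$ subgroups of $\Z^m$ occur as such kernels.
\end{lemma}
\begin{proof}
Choose a maximal independent set $s_1,\ldots,s_k$ in $S$ and a nonzero $k \times k$ minor of these vectors. By Hadamard's inequality, its absolute value lies in $[1,P^k]$. Cramer's rule gives part 1. The index of $\langle s_1,\ldots,s_k \rangle$ in $F \cap (\Lambda \otimes \Q)$ divides the minor, which gives part 2. A reduced triangular basis of $\Lambda$ has coordinates in $[0,1]$ with respect to the $s_i$, which gives part 3. For part 4, keep at most $m$ rows which span the row space and apply Cramer's rule.
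\end{proof}

Write $X(\epsilon) = X(M;\epsilon)$. Let $S(\epsilon)$ be the simplicial set of singular simplices in $M$ of diameter at most $\epsilon$. It has the weak homotopy type of $M$. Passing to vertices defines a map $u : S(\epsilon) \rightarrow X(\epsilon)$.

\begin{lemma} \label{realize}
There are a number $\epsilon_* = \nu^{C}$ and a simplicial map $w$, from the $(n+1)$-skeleton of $X(\epsilon_*)$ to the singular complex of $M$, with the following properties. It is the identity on vertices, it satisfies $\diam w(\sigma) \le \epsilon_*^{-1} \diam \sigma$, and $w u$ is homotopic to the inclusion on the $n$-skeleton of $S(\epsilon_*)$. In particular, $w_* u_*$ is the identity on $\HH_k(M;\Z)$ for $k \le n$.
\end{lemma}
\begin{proof}
Construct $w$ on the nondegenerate simplices, and then the homotopy on the prisms, by induction on the dimension. Each step extends a map from a sphere into a ball of radius $r \le 1/L_0$. By Lemma \ref{contract}, this can be done in the concentric ball of radius $L_0 r$. The number of steps depends only on $n$.
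\end{proof}

\noindent
{\bf Proof of Theorem \ref{th3} :}
Apply Proposition \ref{tame} with $U = M$, $r=1$ and $t = \epsilon_*$. We obtain a chain map
\begin{equation} \label{gmap}
g : C_*(M;\epsilon_*^a) \longrightarrow C_*(M;\epsilon_*),
\end{equation}
homotopic to the inclusion, with $\rank(g) \le CJ$ and $\|g\| \le \nu^{-C}$. Let $A$ be its image. By Lemma \ref{realize}, $g_* u_*$ embeds $\HH_k(M;\Z)$ in $\HH_k(A)$ for $k \le n$. This recovers Gromov's bound $\bb_k(M) \le CJ$. Furthermore, $\HH_k(A) \subset C_k(M;\epsilon_*)/\partial A_{k+1}$, and $\partial A_{k+1}$ is generated by the vectors $\partial g \sigma$. Lemma \ref{linalg}.2 gives $|\Tors \HH_k(M;\Z)| \le \nu^{-CJ}$. \hfill $\square$

\section{The Size of Small Eigenvalues} \label{sect4}

In this section we pass from chains to forms. Proposition \ref{tame} first gives bounded primitives. Applying this on annuli and dualizing, we get a local Poincar\'e lemma in $L^1$. Using that lemma at all scales gives the $L^q$-estimates of Theorem \ref{th1}. We then construct the examples of Theorem \ref{th2}.

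In statements about $\| \cdot \|_\infty$, forms are smooth and bounded. In statements about $\| \cdot \|_1$, their coefficients may be finite measures, $\|\cdot\|_1$ is the total mass and $d$ is taken weakly. For $q \in \{1,\infty\}$ and $L \ge 2$, we say that $P_q(L)$ holds if, for all $x$ and all $r \le 1/L$, each closed form $\omega$ of positive degree on $B(x,Lr)$ has a primitive $\eta$ on $B(x,r)$ with $\|\eta\|_q \le L r \|\omega\|_q$. Integration along the homotopy of Lemma \ref{contract} shows that $P_\infty(CL_0)$ holds.

We use Weil's \v{C}ech--de Rham construction with estimates; compare \cite{CT,Ma}. Given a family of balls $B_i = B(x_i,r_i)$, call $\sigma = (i_0,\ldots,i_k)$ a simplex if any two of its entries $i$, $i'$ satisfy $|x_i x_{i'}| \le r_i + r_{i'}$ and $r_i \le 2 r_{i'}$. Let $\delta$ be the simplicial coboundary.

\begin{lemma} \label{descent}
Assume $P_q(L)$, put $R = (8L)^{n+3}$ and suppose that all $r_i \le 1/R$. Let $\omega$ be a closed $p$-form on $\bigcup_i B(x_i,Rr_i)$, with $p \ge 1$. For $0 \le k < p$ there are $k$-cochains $\eta^k$, with $\eta^k_\sigma$ a $(p-1-k)$-form on a ball containing $B_{i_0}$, and there is a real $p$-cocycle $\varphi$, such that
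\[
d\eta^0 = \omega, \qquad d \eta^k = \delta \eta^{k-1}, \qquad \varphi = \delta \eta^{p-1}.
\]
With the norms on the left taken over $B_{i_0}$, and those on the right over $B(x_{i_0},Rr_{i_0})$,
\begin{equation} \label{desest}
\|\eta^k_\sigma\|_q \le L^C r_{i_0}^{k+1} \|\omega\|_q, \qquad \|\varphi_\sigma\|_q \le L^C r_{i_0}^{p} \|\omega\|_q.
\end{equation}
If $q = \infty$ and $\omega$ is exact then $\varphi$ is a coboundary.
\end{lemma}
\begin{proof}
We define $\eta^k_\sigma$ on $B_\sigma = B(x_{i_0},(8L)^{n+2-k} r_{i_0})$. The concentric ball $L B_\sigma$ is contained in $B_\tau$ for each proper face $\tau$ of $\sigma$. Inductively, $(\delta \eta^{k-1})_\sigma$ is defined and closed on $L B_\sigma$. If $k < p$ then $P_q(L)$ provides $\eta^k_\sigma$. If $k = p$ then it is a constant $\varphi_\sigma$. Each application of $P_q(L)$ multiplies norms by at most $L^C r_{i_0}$, and the balls $L B_{(i)}$ for the vertices $i$ of $\sigma$ lie in $B(x_{i_0},Rr_{i_0})$. This gives (\ref{desest}).

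If $\omega = d\beta$, solve $d\theta^0 = \eta^0 - \beta$ and $d \theta^k = \eta^k - \delta \theta^{k-1}$ for $k \le p-2$ in the same way, on the balls $(8L)^{-1} B_\sigma$. Then $\eta^{p-1} - \delta \theta^{p-2}$, or $\eta^0 - \beta$ if $p=1$, is a real cochain with coboundary $\varphi$.
\end{proof}

Let $\{\rho_i\}$ be a finite partition of unity on an open set, with $\rho_i$ supported in $B_i$, such that indices whose supports meet form a simplex. For a form-valued $k$-cochain $\xi$, put
\[
W \xi \: = \: \sum_\sigma \rho_{i_0} \, d\rho_{i_1} \wedge \ldots \wedge d\rho_{i_k} \wedge \xi_\sigma.
\]
As $\sum_i \rho_i = 1$, we have $dW\xi = W \delta \xi + (-1)^k W d\xi$. It follows that
\begin{equation} \label{collate}
\omega \: = \: \pm W \varphi + d \sum_{k<p} \pm W \eta^k,
\end{equation}
with signs that depend only on $p$ and $k$. By a partition of unity at scale $\epsilon$ on $U$, we will mean one that is subordinate to the $\epsilon$-balls around a maximal $\frac{\epsilon}{2}$-separated subset of $U$, with $|d\rho_i| \le C/\epsilon$. Its multiplicity is at most $C$.

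\begin{proposition} \label{bounded}
Let $r \le 1$ and let $U$ be an open set which is covered by $J'$ balls of radius $r$. If $\omega$ is exact on $U^r$ then it has a primitive $\eta$ on $U$ with $\|\eta\|_\infty \le \nu^{-CJ'} r \|\omega\|_\infty$.
\end{proposition}
\begin{proof}
Assume that $\|\omega\|_\infty = 1$. Take $L = CL_0$ and $t = 1/R$. Apply Lemma \ref{descent} to the balls $B(x,tr/2)$, for all $x \in U^{r/2}$. Then $\varphi$ is a coboundary on $C_*(U^{r/2};tr)$, with $|\varphi| \le \nu^{-C} r^p$.

Put $\epsilon = t^a r$, and let $g$ and $h$ be given by Proposition \ref{tame}. Let $z \in C_p(U;\epsilon) \otimes \R$. Lemma \ref{linalg}.1, applied to the vectors $\partial g \sigma$, gives a real chain $z'$ with
\[
\partial g z' = \partial g z = g \partial z, \qquad \|z'\| \le \nu^{-CJ'} \|\partial z\|.
\]
Since $\varphi$ vanishes on cycles, (\ref{tameeq}) gives
\[
|\varphi(z)| \: = \: |\varphi(g z') + \varphi(h \partial z)| \: \le \: \nu^{-CJ'} r^p \|\partial z\|.
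\]
By the Hahn--Banach theorem, $\varphi = \delta b$ on $C_p(U;\epsilon)$ for some $b$ with $|b| \le \nu^{-CJ'} r^p$. Now use (\ref{collate}) with a partition of unity at scale $\epsilon/2$ on $U$. As $W\varphi = dWb$, the form $\pm Wb + \sum_k \pm W\eta^k$ is a primitive with the required bound.
\end{proof}

\begin{proposition} \label{Lone}
$P_1(\nu^{-C})$ holds.
\end{proposition}
\begin{proof}
Let $L = CL_0$ be such that $P_\infty(L)$ holds, and let $r \le 1/(5L^2)$. Write $B_s = B(x,s)$. Let $\omega$ be a closed $p$-form of finite mass on $B_{5Lr}$, with $p \ge 1$. The inclusion $B_{5r} \rightarrow B_{5Lr}$ is nullhomotopic. Hence $B_{5r}$ is orientable and $\omega$ is exact on it, as a current.

Let $\psi$ be a smooth $(n-p)$-form with compact support in $B_r$. We claim that there is a form $\psi_1$ with compact support in $B_{4r}$ such that
\begin{equation} \label{cpt}
d\psi_1 = d\psi, \qquad \|\psi_1\|_\infty \le \nu^{-C} r \|d\psi\|_\infty.
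\end{equation}
By $P_\infty(L)$, the form $d\psi$ has a primitive $\psi_0$ on $B_{5Lr}$ with $\|\psi_0\|_\infty \le 5L^2 r \|d\psi\|_\infty$. If $p = n$ then $\psi_0 - \psi$ is a constant, equal to the value of $\psi_0$ outside of $B_r$, and we can take $\psi_1 = \psi$. If $p < n$ then $\psi_0 - \psi$ is exact on $B_{5r}$. So $\psi_0$ is exact on $\{r < |x \cdot| < 5r\}$. By Proposition \ref{bounded}, with $J' \le C$, we can write $\psi_0 = d\beta$ on $\{2r < |x \cdot| < 4r\}$, where $\|\beta\|_\infty \le \nu^{-C} r \|\psi_0\|_\infty$. Let $\chi$ be a smooth function which vanishes near $\overline{B}_{2r}$, equals $1$ outside of $B_{3r}$ and has $|d\chi| \le 2/r$. Then $\psi_1 = \psi_0 - d(\chi \beta)$ satisfies (\ref{cpt}).

As $\psi - \psi_1$ is closed and compactly supported in $B_{5r}$, where $\omega$ is exact,
\[
\left| \int \omega \wedge \psi \right| \: = \: \left| \int \omega \wedge \psi_1 \right| \: \le \: \nu^{-C} r \, \|\omega\|_1 \, \|d\psi\|_\infty.
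\]
By the Hahn--Banach and Riesz theorems, the functional $d\psi \mapsto \int \omega \wedge \psi$ is represented by a form on $B_r$ of mass at most $\nu^{-C} r \|\omega\|_1$. Up to sign, this form is a primitive of $\omega$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{th1} :}
Take $L = \nu^{-C}$ from Proposition \ref{Lone}, and the corresponding $R$. For $\ell \ge 0$, put $r_\ell = 2^{-\ell}/R$ and choose a partition of unity $\{\rho_i^\ell\}$ at scale $r_\ell$ on $M$. Let $W_\ell$ be its operator $W$. Let $\omega$ be a smooth exact $p$-form. We apply the $L^1$-case of Lemma \ref{descent} once, to the family consisting of the balls of all of these partitions. Since $\vol B(x,r) \ge c \nu r^n$ for $r \le 1$, we have
\begin{equation} \label{phibound}
|\varphi_\sigma| \: \le \: \nu^{-C} r_{i_0}^{p-n} \int_{B(x_{i_0},Rr_{i_0})} |\omega|.
\end{equation}
Also, $\|W_\ell \eta^k\|_1 \le \nu^{-C} r_\ell \|\omega\|_1$. After possibly changing the sign of $\varphi$, (\ref{collate}) shows that the smooth forms $W_\ell \varphi$ are exact and converge to $\omega$ as distributions.

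The functions $(1-t) \rho_i^\ell$ and $t \rho_i^{\ell+1}$ together form a partition of unity on $M \times [0,1]$. The associated form $W\varphi$ is closed, since $\delta \varphi = 0$. Integrating it over $[0,1]$ gives $W_{\ell+1} \varphi - W_\ell \varphi = d\zeta_\ell$, where by (\ref{phibound}),
\[
|\zeta_\ell(x)| \: \le \: \nu^{-C} r_\ell^{1-n} \int_{B(x,2Rr_\ell)} |\omega|.
\]
The balls here have volume at most $C (Rr_\ell)^n$. Schur's test therefore gives $\|\zeta_\ell\|_{L^q} \le \nu^{-C} r_\ell \|\omega\|_{L^q}$ for all $q \in [1,\infty]$. On summing, we find continuous forms $\zeta^\ell$ with
\begin{equation} \label{approx}
\omega \: = \: W_\ell \varphi + d\zeta^\ell, \qquad \|\zeta^\ell\|_{L^q} \le \nu^{-C} r_\ell \|\omega\|_{L^q}.
\end{equation}

By (\ref{phibound}), $\|W_0 \varphi\|_\infty \le \nu^{-C} \|\omega\|_{L^q}$. Apply Proposition \ref{bounded} to $W_0 \varphi$, with $U = M$ and $r = 1$. As $\vol(M) \le CJ$, this and (\ref{approx}) prove part 2 of the theorem.

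If $\omega$ is a combination of exact eigenforms with eigenvalues at most $\lambda$ then
\begin{equation} \label{pair}
|\langle \omega, d\zeta \rangle| \: = \: |\langle d^* \omega, \zeta \rangle| \: \le \: \sqrt{\lambda} \, \|\omega\|_{L^2} \|\zeta\|_{L^2}.
\end{equation}
Part 2 thus implies that each eigenvalue on exact forms is at least $\nu^{CJ}$. The same holds for all positive eigenvalues, since $d$ identifies coexact $p$-eigenforms with exact $(p+1)$-eigenforms.

The forms $W_\ell \xi$, for $\xi$ a real $p$-cochain, span a space of dimension at most $CJ r_\ell^{-n}$. If there are more eigenvalues than this in $(0,\lambda]$ on exact $p$-forms, we can choose $\omega \ne 0$ in (\ref{pair}) orthogonal to that space. Pairing (\ref{approx}) with $\omega$ then gives $1 \le \nu^{-C} r_\ell \sqrt\lambda$. Take the first $\ell$ for which this inequality fails, and recall that $\bb_p(M) \le CJ$. We conclude that the $p$-form Laplacian has at most $\nu^{-C} J (1+\lambda)^{n/2}$ eigenvalues in $[0,\lambda]$. For $j > \bb_p(M)$ we already know that $\lambda_{p,j} \ge \nu^{CJ}$, so $j \le \nu^{-CJ} \lambda_{p,j}^{n/2}$. This proves part 1. \hfill $\square$

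\medskip
\noindent
{\bf Proof of Theorem \ref{th2} :}
By taking products with a flat torus, we can assume that $n = 5$. The examples are circle bundles over a fixed $4$-manifold $B$, for which multiplication by the Euler class is badly conditioned.

Choose distinct points $s_0, s_1, s_2 \in S^2$. Remove from $S^2 \times S^1 \times S^1$ thin neighborhoods of the circles $s_1 \times S^1 \times \mathrm{pt}$ and $s_2 \times \mathrm{pt} \times S^1$. The result is an oriented cobordism from $S^1 \times S^2$ to itself. Its first homology is freely generated by the circle factors of the two ends, and it contains the torus $s_0 \times S^1 \times S^1$. Glue $2m-1$ copies end to end and cap off with two copies of $S^1 \times D^3$. By the Mayer--Vietoris sequence, the circle factors give independent homology classes $\gamma_1,\ldots,\gamma_{2m}$. The torus $\Sigma_i$ in the $i$-th copy has generators $\gamma_i$ and $\gamma_{i+1}$.

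To reduce the diameter, take a $4$-sphere in the shape of a thickened binary tree, with $2m-1$ leaves and depth $O(\log m)$. Join its $i$-th leaf to the $i$-th copy by an oriented connected sum, away from $\Sigma_i$. Topologically this adds summands $S^1 \times S^3$, so the $\gamma_i$ remain independent. The resulting manifold $B$ is assembled from a fixed finite list of Riemannian pieces. It has $|\sec| \le C$ and $\diam(B) \le C \log m$.

Let $u_i$ be a Thom form of $\Sigma_i$, chosen in the same way in each copy. For $T \in \Z^+$, put $e_T = \sum_i c_i u_i$, where $c_i = 1$ for odd $i$ and $c_i = T$ for even $i$. Let $M_T \rightarrow B$ be a principal $\R/\Z$-bundle with a connection form $\theta$ such that $d\theta = e_T$. Give it the metric $g_B + T^{-2} \theta^2$. The forms $T^{-1} e_T$ are $C^1$-bounded, uniformly in $m$ and $T$, so O'Neill's formulas give $|\sec| \le C$. Also $\diam(M_T) \le C \log m$ and $\vol(M_T) = \vol(B)/T$.

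For closed $1$-forms $\alpha$ and $\alpha'$ on $B$,
\[
\int_B e_T \wedge \alpha \wedge \alpha' \: = \: \sum_i c_i \left( \alpha(\gamma_i) \alpha'(\gamma_{i+1}) - \alpha(\gamma_{i+1}) \alpha'(\gamma_i) \right).
\]
Choose $\alpha$ with $\alpha(\gamma_{2k-1}) = 0$ and $\alpha(\gamma_{2k}) = T^{k-1}$. The sum telescopes to $-\alpha'(\gamma_1)$. Hence $e_T \wedge \alpha = \beta + d\xi$, where $\beta$ is a closed $3$-form, independent of $T$, which is Poincar\'e dual to $\pm\gamma_1$. On $M_T$ we have $\beta = d\eta$, with $\eta = \theta \wedge \alpha - \xi$. Reversing the order of the indices shows that a fixed closed $3$-form $\beta'$, dual to $\gamma_{2m}$, also becomes exact on $M_T$. Now
\[
\left| \int_{M_T} \eta \wedge \beta' \right| \: = \: |\alpha(\gamma_{2m})| \: = \: T^{m-1}.
\]
Since $\beta'$ is exact, the integral is the same for every primitive of $\beta$. Let $\lambda$ be the least eigenvalue on coexact $2$-forms. Using the coexact primitive, we obtain
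\[
T^{m-1} \: \le \: \lambda^{-1/2} \|\beta\|_{L^2(M_T)} \|\beta'\|_{L^2(M_T)} \: = \: C(m) \, \lambda^{-1/2} \, T^{-1}.
\]
Thus $\lambda \le C(m)^2 T^{-2m}$. Dividing lengths by $C \log m$ proves the theorem. \hfill $\square$

\section{Counting Diffeomorphism Types} \label{sect5}

In this section we prove Theorem \ref{th4}. We attach to $M$ a code which takes polynomially many values, and which determines the homotopy type of $M$ together with its rational Pontryagin classes. Proposition \ref{Lclass} bounds these classes by means of Theorem \ref{th1}. Proposition \ref{nil} is a version of Proposition \ref{tame} for nilpotent simplicial groups. The last step is an application of surgery theory, in the spirit of \cite{Su}.

Throughout, $M$ is simply connected and oriented. A quantity is {\em bounded} if it is at most a constant $C(n,D)$, and {\em polynomial} if it is at most $\nu^{-C(n,D)}$. Let $\mathcal L_i(M) \in \HH^{4i}(M;\Q)$ be the Hirzebruch classes. With the notation of (\ref{gmap}), put $\epsilon = \epsilon_*^a$ and $\epsilon' = \epsilon_*^{a+1}$.

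\begin{proposition} \label{Lclass}
For $2 \le k \le n$ there is a homomorphism $\kappa : \HH_k(M;\Z) \rightarrow \Z^{\bb_k(M)}$, with finite kernel, such that\\
1. For each cycle $z \in C_k(M;\epsilon')$, $|\kappa(w_*[z])|$ is at most a polynomial multiple of $\|z\|$, and\\
2. If $k = n - 4i$ then the rational vector $\kappa(\mathcal L_i(M) \cap [M])$ has polynomial norm and bounded denominator.
\end{proposition}
\begin{proof}
We saw that $g_* u_*$ embeds $\HH_k(M;\Z)$ in $A_k/\partial A_{k+1}$. Choose a projection $\pi$ onto boundedly many coordinates which is injective on $A_k$. By Lemma \ref{linalg}.4, the annihilator of $\pi(\partial A_{k+1})$ is spanned over $\Q$ by integral functionals of polynomial norm. Their composites with $\pi g$ are integral cocycles $\varphi$ on $C_k(M;\epsilon)$, of polynomial sup norm, and the classes $u^*[\varphi]$ span $\HH^k(M;\Q)$. Select a basis from among these classes, and let $\kappa$ be evaluation on it. If $\sigma$ is a $k$-simplex of $X(\epsilon')$ then $w\sigma \in S(\epsilon)$ and $uw\sigma = \sigma$. Hence the components of $\kappa(w_*[z])$ are the numbers $\varphi(z)$. This proves part 1.

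The denominators in part 2 divide that of the polynomial $\mathcal L_i$. It remains to bound $\langle \mathcal L_i(M) \cup u^*[\varphi],[M] \rangle$. If $n$ is odd, we replace $M$ by $M \times (\R/\Z)$, and $\varphi$ by its cup product with the $1$-cocycle given by the signed difference of nearby points of $\R/\Z$. So we can assume that $n$ and $k$ are even. Extend $\varphi$ by zero to $M^{k+1}$. Take a partition of unity $\{\rho_y\}$ at scale $\epsilon/4$, indexed by the centers, and replace $\varphi$ by the antisymmetrization of
\[
\sum \varphi(y_0,\ldots,y_k) \, \rho_{y_0}(x_0) \cdots \rho_{y_k}(x_k).
\]
The new function is smooth, has no larger sup norm, and satisfies $\delta \varphi = 0$ on tuples of diameter at most $\epsilon/2$. By the usual prism homotopy, it has the same Alexander--Spanier class.

We now use the localized index of Connes and Moscovici \cite{CM}, with finite propagation speed as in \cite{MW}. Let $\mathcal D = d + d^*$, with the signature grading. Fix an even function $\chi$ with $\chi(0) = 1$, whose Fourier transform is smooth and supported in $[-1,1]$. Put $S = \chi(t\mathcal D)$ and let $B = (1-S)/(t\mathcal D)$, as defined by the functional calculus. Then $B$ is a parametrix for $t\mathcal D$. With respect to the grading, put
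\[
R_t = \begin{pmatrix} S^2 & S(1+S)B \\ t\mathcal D S & -S^2 \end{pmatrix}, \qquad
e = \begin{pmatrix} 0 & 0 \\ 0 & 1 \end{pmatrix}, \qquad \Pi_t = e + R_t.
\]
Then $\Pi_t$ is an idempotent, and $R_t$ has a smooth kernel supported where $|xy| \le 3t$. For smoothing operators $A_0,\ldots,A_k$, put
\[
\tau_\varphi(A_0,\ldots,A_k) = \int_{M^{k+1}} \tr \left( A_0(x_0,x_1) \cdots A_k(x_k,x_0) \right) \varphi(x_0,\ldots,x_k).
\]
For the signature operator, \cite[Theorem 3.9]{CM} says that if $t$ is sufficiently small then
\begin{equation} \label{CM}
\tau_\varphi(R_t,\ldots,R_t) \: = \: c_{n,k} \, \langle \mathcal L_i(M) \cup u^*[\varphi], [M] \rangle,
\end{equation}
where $c_{n,k}$ is a nonzero universal constant.

We claim that the left-hand side is constant for $0 < t \le t_0 = \epsilon/(6k+6)$. Since $\varphi$ is antisymmetric, we can allow $e$ as an argument of $\tau_\varphi$, with value zero. The functional $\tau_\varphi$ is cyclic, and its Hochschild coboundary is $-\tau_{\delta\varphi}$. Put $V = [\dot\Pi_t,\Pi_t]$, so that $\dot\Pi_t = [V,\Pi_t]$. As $k$ is even,
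\begin{align*}
\frac{d}{dt} \tau_\varphi(\Pi_t,\ldots,\Pi_t) \: &= \: (k+1) \, \tau_\varphi([V,\Pi_t],\Pi_t,\ldots,\Pi_t) \\
&= \: -(k+1) \, \tau_{\delta\varphi}(V,\Pi_t,\ldots,\Pi_t).
\end{align*}
The last integral only involves tuples of diameter at most $3(k+1)t \le \epsilon/2$, so it vanishes. This proves the claim.

Thus (\ref{CM}) holds at $t_0$. Its left-hand side is at most $\sup |\varphi| \cdot \|R_{t_0}\|_{HS}^{k+1}$ in absolute value. The entries of $R_{t_0}$ are fixed Schwartz functions of $t_0 \mathcal D$, so the Hilbert--Schmidt norm satisfies
\[
\|R_{t_0}\|_{HS}^2 \: \le \: C \sum_{p,j} (1 + t_0^2 \lambda_{p,j})^{-n}.
\]
This is polynomial, by Theorem \ref{th1}.1 and the bound on the Betti numbers.
\end{proof}

We recall some facts about simplicial groups \cite{May}. If $Z$ is a simplicial set with one vertex then Kan's loop group $GZ$ is free in degree $k-1$ on the $k$-simplices outside of the image of $s_0$. Degeneracies take generators to generators, and faces take them to words of length at most $2$. The functor $G$ has a right adjoint $\overline W$, with $(\overline W H)_k = H_{k-1} \times \ldots \times H_0$. The unit $Z \rightarrow \overline W G Z$ is a weak equivalence. The normalized complex of the abelianization of $GZ$ is, up to a shift and a sign, the reduced normalized chain complex $\overline C_*(Z)$.

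Let $\Gamma_1 \supset \Gamma_2 \supset \ldots$ denote the lower central series. Curtis proved that if $Z$ is simply connected then the connectivity of $\Gamma_s GZ$ tends to infinity with $s$, uniformly in $Z$ \cite{Cu}. We can therefore fix $s = s(n) \ge 2$ so that, with
\[
\Phi Z \: = \: \overline W (GZ/\Gamma_s GZ),
\]
the map $Z \rightarrow \Phi Z$ is an isomorphism on $\pi_k$ for $k \le n+1$ whenever $Z$ is simply connected. For any $Z$, sending $(h_{k-1},\ldots,h_0)$ to the abelianization of $h_{k-1}$ defines a natural chain map
\[
\theta : \overline C_*(\Phi Z) \longrightarrow \overline C_*(Z).
\]
It is a left inverse of the map induced by $Z \rightarrow \Phi Z$.

\begin{proposition} \label{nil}
There are a number $\epsilon_0 \le \epsilon'$ and a spanning tree $\mathcal T \subset X(\epsilon_0)$ with the following property. Put $Z = X(\epsilon')/\mathcal T$. There is a bounded list of words $y_1,\ldots,y_m$ in $GZ$, of degrees less than $n$ and of polynomial length, which is closed under the faces and degeneracies between these degrees. If $H$ is the truncated simplicial subgroup of $GZ/\Gamma_s GZ$ that they generate, then the natural homomorphism
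\[
G(X(\epsilon_0)/\mathcal T) \longrightarrow GZ/\Gamma_s GZ
\]
is homotopic to one which takes values in $H$ in degrees less than $n$.
\end{proposition}
\begin{proof}
Put $\epsilon_{s-1} = \epsilon'$ and $\epsilon_\ell = \epsilon_{\ell+1}^a$. Fix a basepoint in $M$. Join every other point to a point which is $\epsilon_0$ closer to the basepoint along a minimal geodesic, or to the basepoint itself if that is within distance $\epsilon_0$. This defines a spanning tree $\mathcal T$ of polynomial depth. Put $Z_\ell = X(\epsilon_\ell)/\mathcal T$ and $G^\ell = GZ_\ell$.

The projection $C_*(M;\epsilon_\ell) \rightarrow \overline C_*(Z_\ell)$ has a chain section of polynomial norm. To construct it, close up each edge by a path in $\mathcal T$, leave the higher simplices unchanged, and then apply the natural splitting of the normalization. By Proposition \ref{tame}, the map $\overline C_*(Z_\ell) \rightarrow \overline C_*(Z_{\ell+1})$ is therefore homotopic, with polynomial norm, to a map of bounded rank. The Dold--Kan correspondence is given in each degree by universal formulas. It turns this into a simplicial homotopy of polynomial norm, from the abelianization of $G^\ell \rightarrow G^{\ell+1}$ to a map of bounded rank. Here and below, the estimates refer to generators of degree less than $n$.

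We lift this to a homotopy of homomorphisms $G^\ell \rightarrow G^{\ell+1}$ which starts at the natural map. The lift is constructed on the nondegenerate generators, by induction on their degree $k$. For each one, we have to extend a map from $(\partial \Delta^k \times \Delta^1) \cup (\Delta^k \times 0)$ to $\Delta^k \times \Delta^1$, with prescribed abelianization. This amounts to filling $k+1$ horns. To fill one, lift the prescribed abelian filler to a word $y$ whose length is its norm. Dividing the horn by the faces of $y$ gives a horn in $\Gamma_2 G^{\ell+1}$. Fill this by Moore's formula \cite[Theorem 17.1]{May}, and multiply by $y$. Moore's filler is a bounded product of faces and degeneracies of the entries of the horn and their inverses. Since the induction has boundedly many stages in the relevant degrees, all lengths remain polynomial.

Let $\gamma_\ell : G^\ell \rightarrow G^{\ell+1}$ be the end of the lifted homotopy. It sends generators to words of polynomial length, and its abelianization has bounded rank. By Lemma \ref{linalg}.3, in each degree there is a subgroup $F^{\ell+1}$ of $G^{\ell+1}$, generated by boundedly many words of polynomial length, with $\gamma_\ell(G^\ell) \subset F^{\ell+1} \cdot \Gamma_2 G^{\ell+1}$. Commutators are multilinear modulo higher commutators, so
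\[
\gamma_\ell(\Gamma_j G^\ell) \: \subset \: F^{\ell+1} \cdot \Gamma_{j+1} G^{\ell+1} \qquad \text{for all } j \ge 1.
\]
By induction on $\ell$, the image of $\gamma_{\ell-1} \cdots \gamma_0$ lies, modulo $\Gamma_{\ell+1} G^\ell$, in the subgroup generated by $F^\ell$ and the images of $F^1,\ldots,F^{\ell-1}$ under the $\gamma$'s. Take $\ell = s-1$. This subgroup has boundedly many generators of polynomial length, and we close up the list under the simplicial operators.
\end{proof}

Let $Y \subset \Phi Z$ be the $n$-skeleton of $\overline W H$. It depends only on $H$ in degrees less than $n$. We identify $\HH_*(Z)$ with $\HH_*(X(\epsilon'))$.

\begin{lemma} \label{model}
There are maps $i : M \rightarrow |Y|$ and $q : |Y| \rightarrow M$ such that on integral homology in degrees $2,\ldots,n$, we have $q_* = w_* \theta_*$ and $q_* i_* = \mathrm{Id}$.
\end{lemma}
\begin{proof}
Deform the map $M \simeq |S(\epsilon_0)| \rightarrow |Z_0|$, induced by $u$, into the $n$-skeleton. The adjoint of the homomorphism from Proposition \ref{nil} sends this skeleton into $Y$. Let $i$ be the composite. As a map to $|\Phi Z|$, it is homotopic to $u$ followed by $Z \rightarrow \Phi Z$. Hence $\theta_* i_* = u_*$.

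Let $\mathcal P$ be a Kan complex with one vertex which represents the $n$-th Postnikov section of $M$. As $\pi_k(\mathcal P) = 0$ for $k > n$, the map $w$ gives rise to a simplicial map $Z \rightarrow \mathcal P$ on the whole complex. By the choice of $s$, the map $\mathcal P \rightarrow \Phi \mathcal P$ is a homology isomorphism in degrees at most $n$, and Postnikov truncation gives it a homotopy left inverse. In these degrees the left inverse must induce $\theta_*$. Since $\dim Y \le n$, the composite
\[
Y \longrightarrow \Phi Z \longrightarrow \Phi \mathcal P \longrightarrow \mathcal P
\]
lifts up to homotopy to a map $q : |Y| \rightarrow M$. The naturality of $\theta$ gives $q_* = w_* \theta_*$. Then $q_* i_* = w_* u_* = \mathrm{Id}$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{th4} :}
Fix one finite abelian group in each isomorphism class. For $2 \le k \le n$, let $T_k$ be the one isomorphic to $\Tors \HH_k(M;\Z)$. Combining $\kappa$ with a projection onto the torsion gives an embedding
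\[
\widehat\kappa : \HH_k(M;\Z) \longrightarrow \Z^{\bb_k(M)} \oplus T_k.
\]
The words $y_j$ of degree $k-1$ have abelianizations $\overline y_j \in \overline C_k(Z)$. Let $\Lambda_k$ be the lattice of integer vectors $\xi$ for which $\sum_j \xi_j \overline y_j$ is a cycle. The code of $M$ consists of\\
1. The number and degrees of the $y_j$, and the action of the simplicial operators on this list,\\
2. The relations satisfied by the $y_j$ in $GZ/\Gamma_s GZ$,\\
3. The numbers $\bb_k(M)$, the groups $T_k$, the lattices $\Lambda_k$ and the homomorphisms $\xi \mapsto \widehat\kappa \, w_* [\sum_j \xi_j \overline y_j]$ on $\Lambda_k$, and\\
4. The vectors $\kappa(\mathcal L_i(M) \cap [M])$, for $n - 4i \ge 2$.

We claim that the number of possible codes is polynomial. Item 1 has boundedly many values. For item 2, work in one degree. The Magnus expansion embeds a free group modulo $\Gamma_s$ into the free associative ring modulo terms of degree at least $s$ \cite[Chapter 5]{MKS}. The relations among the $y_j$ are thus determined by the linear relations among the monomials of degree less than $s$ in the elements $y_j - 1$. There are boundedly many such monomials, and each has polynomial $\ell^1$-norm. Lemma \ref{linalg}.4 gives a polynomial number of possibilities.

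In item 3, the groups $T_k$ are counted by Theorem \ref{th3}, and the lattices $\Lambda_k$ by Lemma \ref{linalg}.4. There are at most $|T_k|^m$ homomorphisms $\Lambda_k \rightarrow T_k$. The other component is determined by its values on a rational basis of $\Lambda_k$, which we can choose to consist of integer vectors of polynomial norm. As $k \ge 2$ and $\mathcal T$ is a tree, a cycle in $\overline C_k(Z)$ is a normalized cycle of $X(\epsilon')$, so it lifts to a cycle in $C_k(M;\epsilon')$ of comparable norm. By Proposition \ref{Lclass}.1, the values in question are polynomial. Item 4 is counted by Proposition \ref{Lclass}.2. This proves the claim.

Suppose that $M$ and $M'$ have the same code. Items 1 and 2 identify $H$ with $H'$, and hence $Y$ with $Y'$. Given a $k$-cycle of $Y$, write the first entry of each of its simplices as a word in the $y_j$ and count exponents. This expresses its images under $\theta$ and $\theta'$ by the same vector $\xi \in \Lambda_k$. By item 3 and Lemma \ref{model}, $\widehat\kappa q_* = \widehat\kappa' q'_*$. Since $q_*$ and $q'_*$ are onto, the embeddings $\widehat\kappa$ and $\widehat\kappa'$ have the same image. The map $f = q' i : M \rightarrow M'$ satisfies $\widehat\kappa' f_* = \widehat\kappa$. It is therefore a homology isomorphism, and so a homotopy equivalence.

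By item 4, $f$ preserves the orientation and $f^* \mathcal L_i(M') = \mathcal L_i(M)$ when $n - 4i \ge 2$. This also holds if $n - 4i = 1$, as the cohomology group vanishes, and if $n = 4i$, by the signature theorem. Thus $f$ preserves the rational Pontryagin classes.

It remains to count the manifolds $M$ which admit such a homotopy equivalence to a fixed $M'$. For a closed simply connected manifold of dimension $n \ge 5$, the normal invariant maps the smooth structure set to $[M',G/O]$, and its fibers are the orbits of the finite group $bP_{n+1}$ \cite{Br,Wa}. Give $[M',G/O]$ the Whitney sum. The image in $[M',BSO]$ of the normal invariant of $f$ is the difference of the two tangent bundles. It has trivial rational Pontryagin classes, so it is torsion. The homotopy groups of the fiber of $G/O \rightarrow BSO$ are finite, so the normal invariant is torsion too.

As $G/O$ is an infinite loop space, $[M',G/O]$ is computed by an Atiyah--Hirzebruch spectral sequence. Its differentials vanish rationally, and hence
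\[
|\Tors [M',G/O]| \: \le \: \prod_{k=1}^n \left| \Tors \HH^k(M';\pi_k(G/O)) \right|.
\]
The right-hand side is polynomial, by Theorem \ref{th3}, the bound on the Betti numbers and the universal coefficient theorem. So each of the polynomially many codes accounts for polynomially many diffeomorphism types. \hfill $\square$

\medskip
\noindent
{\bf Example 1 :} For $l \in \Z^+$, let $M_l$ be the quotient of the product of unit spheres $S^3 \times S^5$ by the free isometric circle action $z \cdot (x,y) = (z^l x, z y)$. It is simply connected and nonnegatively curved. Its diameter is at most $\sqrt2 \pi$ and its volume is proportional to $(1+l^2)^{-1/2}$. It is an $S^3$-bundle over $\mathbb{C} P^2$ with Euler number $l^2$, so $\HH^4(M_l;\Z) = \Z/l^2\Z$. After rescaling, we see that for small $v$ the class $\mathcal M(7,0,v)$ contains at least $c/v$ simply connected homotopy types, and a manifold with torsion of order at least $c/v^2$.

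\end{document}
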